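\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[subsubsection]{Definition}

\newcommand{\A}{\mathbf{A}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\OL}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\gal}{\mathrm{gal}}
\newcommand{\hot}{\widehat{\bigotimes}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sym}{Sym}
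\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}

\title{Vanishing Hecke Eigenvalues of Hilbert Modular Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix a totally real field, a level, and a prime $\p$ of degree one. We prove that, when one weight varies and the others are held fixed, only finitely many Hilbert newforms without CM satisfy $a_{\p}=0$. There is no hypothesis on the residue characteristic $p$, on the other primes above $p$, or on the residual representation.
\end{abstract}

\maketitle

\section{Introduction}

Whether Ramanujan's $\tau(p)$ can ever be zero is a well-known question of Lehmer~\cite{Leh}. In higher level, the coefficient $a_p(f)$ of a newform certainly can be zero. This happens systematically when $f$ has CM by a field in which $p$ is inert, and sporadically otherwise. Talebizadeh Sardari~\cite{Sar} conjectured that, if $p$ and the level are fixed, the sporadic examples stop once the weight is large. Calegari and Talebizadeh Sardari~\cite{CS} proved this for $p>2$ and forms of even weight.

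Here we study the problem over an arbitrary totally real field $F$. A \emph{newform} will mean a cuspidal automorphic representation $\pi$ of $\GL_2(\A_F)$ with central character of finite order, which is holomorphic of weight $(k_\tau)_{\tau:F\to\R}$, where the $k_\tau\ge2$ all have the same parity. A prime $\p\mid p$ has \emph{degree one} if $F_{\p}=\Q_p$. We prove:

\begin{theorem}\label{thm:main}
Let $\n$ be a non-zero ideal of $\OL_F$, let $\p\nmid\n$ be a prime of degree one, and let $\tau$ be a real place of $F$. Fix the weights at the real places other than $\tau$. As $k_\tau$ varies, only finitely many non-CM newforms of level dividing $\n$ satisfy $a_{\p}(\pi)=0$.
\end{theorem}

For $F=\Q$, this is the main theorem of~\cite{CS} without its restrictions on $p$ and on the weight. For general $F$, the hypothesis concerns a single prime. The form may be ramified or non-ordinary at the other primes above $p$, and no relation between $\tau$ and $\p$ is required.

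Several weights may vary if the same number of eigenvalues vanish. Fix an isomorphism $\C\simeq\Qbar_p$. Each prime $v\mid p$ of degree one is then induced by exactly one real embedding $\tau_v$, and we write $k_v=k_{\tau_v}$.

\begin{theorem}\label{thm:general}
Let $S$ be a non-empty set of primes of degree one above $p$, none dividing $\n$. Fix the weights at the real places other than the $\tau_v$ for $v\in S$. Consider the non-CM newforms with these weights, of level dividing $\n$, such that $a_v(\pi)=0$ for all $v\in S$.
\begin{enumerate}
\item For any line through the origin in $\R^S$, only finitely many of them have $(k_v-1)_{v\in S}$ on that line.
\item The number of them with $k_v\le X$ for all $v\in S$ is $O(X^{|S|-1})$.
\end{enumerate}
\end{theorem}

For suitable $\n$, the CM forms satisfying the conditions of part~(2) number $\gg X^{|S|}$. One would like to have finiteness with all weights varying independently, and for primes of any degree. We prove neither of these statements, and our bounds are ineffective.

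\subsection{Comparison with the case of parallel weight}
The proof in~\cite{CS} follows an idea of Ghate and Vatsal~\cite{GV}, which was applied to ordinary Hilbert modular forms in~\cite{BGV}. Infinitely many examples would lie in a $p$-adic family. One specializes the family to weight one, where the Galois representations have finite image, and concludes from the list of finite subgroups of $\mathrm{PGL}_2(\C)$.

The family arising in Theorem~\ref{thm:main} reaches only \emph{partial} weight one, and its weights there need not even have the same parity. No Artin representations appear, and non-CM forms of partial weight one do exist~\cite{MS}. Stubley~\cite{Stu}, building on work of Hida~\cite{Hida}, reproved the theorem of Ghate and Vatsal using Hecke fields in place of finite images, and proposed this as a route to partial weight one. We borrow his first step: Galois conjugation in weight one forces the Hecke polynomials of a family to be finite sums of exponentials, with algebraic bases. He then appeals to Hida's theorems on ordinary families. We instead conjugate the exponents to manufacture new deformations, and use the fact that a deformation ring is Noetherian. The result is a rigidity theorem for families of Galois representations, proved in the appendix.

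We use no modularity lifting theorem directly. The family is built from the $p$-adic Langlands correspondence for $\GL_2(\Q_p)$, using the results of Pa\v{s}k\={u}nas and Tung~\cite{PT}. Its weight one points are shown to be classical by $p$-adic uniformization, together with the work of Colmez~\cite{Col19} and of Dospinescu and Le Bras~\cite{DLB}, who use uniformization similarly in weight two. For $F=\Q$, a general classicality theorem in weight one was proved by other means by Pan~\cite{Pan}.

\subsection{Preliminaries on automorphic representations}
We shall restrict representations to $\SL_2$, so it is convenient to ignore twists. Say that a cuspidal representation $\pi$ of $\GL_2(\A_F)$ has \emph{weight} $k=(k_\tau)$, with $k_\tau\ge1$, if each $\pi_\tau$ is a twist of the discrete series, or limit of discrete series, of lowest weight $k_\tau$. Call $k$ \emph{cohomological} if the $k_\tau$ are at least $2$ and have the same parity. Put $|k|=\sum k_\tau$ and $d=[F:\Q]$, and let $F^{\gal}\subset\C$ be the Galois closure of $F$.

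Let $\Sigma$ be a finite set of primes containing those above $p$. The letter $\lambda$ denotes a prime outside $\Sigma$, and $\ell$ denotes its residue characteristic. Suppose that each $\pi_\lambda$ is a twist of an unramified representation, with Satake parameters $\alpha_\lambda,\beta_\lambda$, and set
$$\theta_\pi(\lambda)=\alpha_\lambda/\beta_\lambda+1+\beta_\lambda/\alpha_\lambda .$$
This is the eigenvalue of $h_\lambda=(T_\lambda+1)/N\lambda$, where $T_\lambda$ is the $\SL_2(\OL_{F_\lambda})$-double coset of $\mathrm{diag}(\varpi_\lambda,\varpi_\lambda^{-1})$.

Call a system of eigenvalues $\theta$ \emph{dihedral} if there is a quadratic extension of $F$, unramified at the primes outside $\Sigma$, such that $\theta(\lambda)=-1$ for every inert $\lambda$. There are only finitely many such extensions. By strong multiplicity one, $\theta_\pi$ is dihedral exactly when $\pi$ is isomorphic to a non-trivial twist of itself. For a newform, this means that $\pi$ has CM.

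\begin{lemma}\label{lem:rational}
Let $\pi$ be as above, of weight $k$.
\begin{enumerate}
\item For $\sigma\in\Aut(\C/F^{\gal})$, there is a cuspidal $\pi'$ of weight $k$ whose component at each finite place is a twist of the $\sigma$-conjugate of that of $\pi$.
\item The number $\ell^{|k|+d}\theta_\pi(\lambda)$ is an algebraic integer, and all conjugates of $\theta_\pi(\lambda)$ have absolute value at most $3N\lambda$.
\item If $k$ is cohomological, there is a semisimple $r_\pi:G_{F,\Sigma}\to\SO_3(\Qbar_p)$ with Frobenius traces $\theta_\pi(\lambda)$ and Hodge--Tate weights $0,\pm(k_\tau-1)$. Its image is Zariski dense unless $\theta_\pi$ is dihedral.
\end{enumerate}
\end{lemma}

\begin{proof}
These facts are standard, but we recall why (1) and (2) need no parity condition. Use the Shimura variety for the subgroup of $\mathrm{Res}_{F/\Q}\GL_2$ with rational determinant. It is a moduli space of polarized abelian varieties over $\Q$, and $\bigotimes\omega_\tau^{k_\tau}$ is defined over $F^{\gal}$ for every $k$ (see~\cite[\S1.2]{Katz}). Thus $\Aut(\C)$ acts on cusp forms, commuting with $\SL_2(\A_F^\infty)$ and permuting the entries of $k$. The irreducible $\SL_2(\A_F^\infty)$-modules which occur in weight $k$ are constituents of cuspidal representations of weight $k$, and every such cuspidal representation contributes. Two irreducible representations of a local $\GL_2$ which share an $\SL_2$-constituent are twists. This proves~(1).

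The correspondence $T_\lambda$ is defined by quasi-isogenies which become isogenies after multiplication by $\ell$. So $\ell^{|k|}T_\lambda$ preserves the lattice of forms with integral $q$-expansions at all cusps. In every weight, the eigenvalues of $T_\lambda$ are bounded by its degree $N\lambda^2+N\lambda$. This proves~(2).

For~(3), the identity component of the id\`ele class group of $F$ is uniquely divisible, so some twist of $\pi$ has central character of finite order. Take $r_\pi$ to be the trace zero adjoint of its Galois representation~\cite{Tay,BR,Ski}. The latter is irreducible, and it has infinite projective image because its Hodge--Tate weights are distinct. So its projective image is either dihedral or Zariski dense.
\end{proof}

We also use the following result of Labesse and Langlands~\cite[\S\S6--7]{LL}.

\begin{theorem}\label{thm:LL}
Let $B/F$ be a quaternion division algebra. Every automorphic representation of $\SL_1(B)$ is a constituent of the restriction of an automorphic representation of $B^\times$. If an automorphic representation of $B^\times$ has cuspidal non-dihedral Jacquet--Langlands transfer, then every constituent of its restriction is automorphic.
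\end{theorem}

\subsection{Preliminaries on the $p$-adic Langlands correspondence}
Coefficients lie in a finite extension $L$ of $\Q_p$, enlarged when necessary, with ring of integers $\OL$. To an absolutely irreducible two-dimensional representation $V$ of $G_{\Q_p}$ there corresponds an irreducible unitary Banach representation $\Pi(V)$ of $\GL_2(\Q_p)$, for every $p$~\cite{Col10,CDP}. Its restriction to $\SL_2(\Q_p)$ does not change if $V$ is twisted. We say that $\Pi(V)$ is the \emph{universal completion} of a dense locally analytic subrepresentation if every continuous invariant seminorm on the latter is bounded by a multiple of the norm of $\Pi(V)$.

Let $K/\Q_p$ be unramified and quadratic. As in~\cite{CS}, let $\varepsilon_2$ be the character of $G_K$ which corresponds to the identity on $\OL_K^\times$ and is trivial on $p$. Let $\pi^0$ be an unramified principal series whose Satake parameters have sum zero; it is unique up to twist.

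Let $D$ be the quaternion division algebra over $\Q_p$, and let $D^1=\SL_1(D)$. Let $(\Omega_n)_n$ be a compatible system of connected components, over $\C_p$, of Drinfeld's coverings of the $p$-adic upper half plane. The group $\SL_2(\Q_p)\times D^1$ acts on $\Omega_n$, and on the line bundle $\omega$ pulled back from $\OL_{\mathbf{P}^1}(-1)$.

\begin{theorem}\label{thm:local}
Let $V$ be absolutely irreducible.
\begin{enumerate}
\item If $V=\Ind_{G_K}^{G_{\Q_p}}\varepsilon_2^{w}$ with $w\ne0$, then $\Pi(V)$ is the universal completion of a twist of $\Sym^{|w|-1}\otimes\pi^0$.
\item If $V$ is de Rham, with Hodge--Tate weights differing by $w>0$, then $\Pi(V)$ contains a dense subrepresentation which is a twist of the tensor product of $\Sym^{w-1}$ with a smooth representation.
\item $\Pi(V)$ is the universal completion of its locally analytic vectors $\Pi(V)^{\an}$.
\item Suppose that $V$ has finite image. Let $\rho$ be the representation of $D^\times$ attached to $V$ by the classical Langlands and Jacquet--Langlands correspondences. For large $n$, there is an $\SL_2(\Q_p)$-equivariant topological isomorphism
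$$(\Pi(V)^{\an})^*\,\widehat\otimes_L\,\C_p\simeq\Hom_{D^1}(\rho,H^0(\Omega_n,\omega)).$$
\end{enumerate}
\end{theorem}

Part~(1) combines~\cite[Prop.~3.1.2]{Bre} with the main theorem of~\cite{BB}. Part~(2) is in~\cite[Ch.~VI]{Col10} and~\cite{CDP}, and part~(3) is the main theorem of~\cite{CD}.

For part~(4), let $M=D_{\mathrm{pst}}(V)$. Colmez~\cite{Col19} defines representations $\Pi(M,i)$ for $i\in\Z$, with $\Pi(M,0)=\Pi(V)^{\an}$. The actions on their duals differ by powers of an automorphy factor in an operator $\partial$. Dospinescu and Le Bras~\cite[Thms.~1.2, 1.4, 1.7]{DLB} identify $\Pi(M,-1)^*$ and $\Pi(M,1)^*$, up to twist, with the $\rho$-parts of the functions and of the $1$-forms on the Drinfeld tower, in such a way that $\partial$ becomes the coordinate $z$. Hence $\Pi(M,0)^*$ is the $\rho$-part of the sections of $\omega$. See~\cite{CDN} for arbitrary central characters, and~\cite[Rem.~0.11]{Col19} and~\cite[\S11]{Van} for the change of weight. Since $D^\times$ permutes the geometric components of the tower through the reduced norm, Frobenius reciprocity gives the form stated above.

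\section{The Argument}

\subsection{Some reductions}\label{sec:reductions}
Theorem~\ref{thm:main} is the case $S=\{\p\}$ of Theorem~\ref{thm:general}(1), since we may choose $\C\simeq\Qbar_p$ so that $\tau=\tau_{\p}$. There are finitely many newforms of given weight and level. So for Theorem~\ref{thm:general}(1) it is enough to bound the weights.

If $d$ is odd, choose a totally real quadratic extension $F'/F$ in which the primes of $S$ split, and let $S'$ be the set of primes above $S$. The base changes of our forms have bounded level, are cuspidal and non-CM by Lemma~\ref{lem:rational}(3), and have $a_{v}=0$ for $v\in S'$. Their weights are fixed away from $S'$, and a line in $\R^S$ gives a line in $\R^{S'}$. We therefore assume that $d$ is even, and return to this point for part~(2) in~\S\ref{sec:count}.

Let $\Sigma$ be the set of primes dividing $\n p$. Let $U\subset\SL_2(\A_F^{\infty,S})$ be the principal congruence subgroup of level $\n$. For $w\in\Z^S$, let $k(w)$ be the weight which equals $|w_v|+1$ at $\tau_v$ and takes the fixed values elsewhere.

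\begin{df}
Given $w\in\Z^S$ and irreducible smooth representations $(\kappa_v)_{v\in S}$ of $\GL_2(\Q_p)$, let $\Theta(w;(\kappa_v))$ be the set of non-dihedral systems $\theta_\pi$, where $\pi$ is cuspidal of weight $k(w)$, has a non-zero $U$-fixed vector, and has $\pi_v$ a twist of $\kappa_v$ for all $v\in S$. Write $\Theta(w)$ when every $\kappa_v$ is $\pi^0$.
\end{df}

Every form in Theorem~\ref{thm:general} gives an element of $\Theta(w)$, with $w_v=k_v-1$. By Lemma~\ref{lem:rational}(1),
\begin{equation}\label{eq:conj}
\sigma\,\Theta(w;(\kappa_v))=\Theta(w;({}^\sigma\kappa_v))\qquad\text{for }\sigma\in\Aut(\C/F^{\gal}).
\end{equation}

\subsection{Local families}\label{sec:localfamily}
The group of elements of norm one in $K$ has the form $\mu\times\gamma^{\Z_p}$, where $\mu$ is finite and $\gamma\equiv1\bmod p$ has infinite order. For $z\in K^\times$, write
$$z/\bar z=\nu(z)\gamma^{a(z)},\qquad \nu(z)\in\mu,\quad a(z)\in\Z_p .$$
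We regard $\nu$ and $a$ as homomorphisms on $G_K$. Put $m=2|\mu|$ and $u=\gamma^{m/2}$.

Fix $w^0\in\Z_{>0}^S$ with $k(w^0)$ cohomological. For $v\in S$, let $\Lambda_v=\OL\llbracket Y_v-1\rrbracket$, and define
$$\chi_v=\varepsilon_2^{w_v^0}\,Y_v^{a},\qquad V_v=\Ind_{G_K}^{G_{\Q_p}}\chi_v .$$
Since $a$ vanishes on $\Q_p^\times$, the determinant of $V_v$ does not depend on $Y_v$. The ratio of $\chi_v$ to its conjugate is
\begin{equation}\label{eq:ratio}
\chi_v/\chi_v^c=\nu^{w_v^0}\,(\gamma^{w_v^0}Y_v^2)^{a}.
\end{equation}
A specialization of $V_v$ is irreducible exactly when this ratio is non-trivial. The product $\varepsilon_2\varepsilon_2^c$ extends to $G_{\Q_p}$. So for $i\in\Z$ and $\zeta\in\mu_{p^\infty}$,
\begin{equation}\label{eq:special}
V_v|_{Y_v=u^i\zeta}\ \text{ is a twist of }\ \Ind_{G_K}^{G_{\Q_p}}\bigl(\varepsilon_2^{w_v^0+mi}\zeta^{a}\bigr).
\end{equation}

\begin{lemma}\label{lem:family}
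There is a $\Lambda_v[\GL_2(\Q_p)]$-module $\BB_v$ with the following properties.
\begin{enumerate}
\item It is the completion of a free $\Lambda_v$-module at the maximal ideal. Its reduction modulo that ideal is smooth of finite length, with a central character.
\item At any point where $V_v$ is absolutely irreducible, $\BB_v$ specializes to the unit ball of a non-zero Banach representation of finite length, all of whose irreducible subquotients are isomorphic to $\Pi(V_v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R$ be the pseudodeformation ring, with determinant $\det V_v$, of the residual representation of $V_v$. The trace of $V_v$ gives a map $R\to\Lambda_v$. Consider the corresponding block of locally finite representations of $\GL_2(\Q_p)$. Let $P$ be the projective generator of the Pontryagin dual category used in~\cite{PT}, and let $\mathsf E=\End(P)$. We need three facts.

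First, $\mathsf m\mapsto\mathsf m\,\widehat\otimes_{\mathsf E}P$ is an equivalence from pseudocompact $\mathsf E$-modules to the dual category. Second, $\mathsf E$ is a finite $R$-algebra, and $R[1/p]$ is the centre of $\mathsf E[1/p]$~\cite[Thms.~1.3, 1.4]{PT}. Third, suppose that $\mathsf m$ is finite and free over $\OL$, and that $R$ acts on it through the trace of an absolutely irreducible $V$. Then the Banach dual of $\mathsf m\,\widehat\otimes_{\mathsf E}P$ has finite length, and $\Pi(V)$ is its only irreducible subquotient~\cite[Thm.~1.2 and \S6]{PT}.

Let $\mathsf m$ be the double $\Lambda_v$-dual of $\mathsf E\otimes_R\Lambda_v$. It has finite positive rank by the second fact. It is free over $\Lambda_v$, since $\Lambda_v$ is regular local of dimension two. By exactness, a regular system of parameters of $\Lambda_v$ is a regular sequence on the compact module $N=\mathsf m\,\widehat\otimes_{\mathsf E}P$. Hence $N$ is a product of copies of $\Lambda_v$. Its reduction has finite length, because that of $\mathsf m$ does. We take $\BB_v=\Hom^{\mathrm{cts}}_{\Lambda_v}(N,\Lambda_v)$. This commutes with specialization, and the third fact gives~(2).
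\end{proof}

\subsection{A global family}
Let $B/F$ be the quaternion algebra ramified exactly at the real places, and let $H=\SL_1(B)$. Put
$$G=\prod_{v\in S}\SL_2(\Q_p),\qquad \Gamma=H(F)\cap U,\qquad W=\bigotimes_{\tau\notin\{\tau_v\}}\Sym^{k_\tau-2}L^2 .$$
Then $\Gamma$ is discrete and cocompact in $G$. The group $H(F)$ acts on $W$ through the primes above $p$ which are \emph{not} in $S$. Hence there is a lattice $W^0\subset W$ stable under all elements of $H(F)$ that are integral at those primes. By strong approximation, the $h_\lambda$ act as commuting double coset operators on the $\Gamma$-invariants and $\Gamma$-coinvariants below.

Let $\Lambda_S=\OL\llbracket Y_v-1:v\in S\rrbracket$, with maximal ideal $\m$. Let $\BB$ be the completed tensor product of the $\BB_v$ over $\OL$. A \emph{point} of $\Lambda_S$ is a continuous $\OL$-algebra map $x:\Lambda_S\to\Qbar_p$, which we specify by the values of the $Y_v$.

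\begin{df}
Let $\mathcal M$ be the $\m$-adic completion of the module of coinvariants $(\BB\otimes_{\OL}\Hom(W^0,\OL))_\Gamma$. For a point $x$, let $\EE(x)$ be the set of non-dihedral systems of eigenvalues of the $h_\lambda$ on $\mathcal M_x=\mathcal M\otimes_{\Lambda_S,x}\Qbar_p$.
\end{df}

\begin{lemma}\label{lem:finite}
The $\Lambda_S$-module $\mathcal M$ is finitely generated. If all the specializations $V_{v,x}$ are irreducible, then the systems of eigenvalues in $\mathcal M_x$ are those in the finite-dimensional space
$$\HH(x)=\Hom_\Gamma^{\mathrm{cts}}\Bigl(\hot_{v\in S}\Pi(V_{v,x}),\,W\Bigr).$$
\end{lemma}

\begin{proof}
The subgroup $\Q_p^\times\SL_2(\Q_p)$ has finite index in $\GL_2(\Q_p)$. So $\BB/\m\BB$ is a finitely generated smooth representation of $G$. It is therefore a quotient of finitely many copies of the permutation module on $G/J$, for some compact open $J$. Since $\Gamma\backslash G/J$ is finite, $\mathcal M/\m\mathcal M$ is finite. Nakayama's lemma gives the first claim.

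Enlarge $L$ so that $x$ is defined over it, and let $\BB_x$ be the Banach space obtained by specializing $\BB$. By construction, the dual of the fibre of $\mathcal M$ at $x$ is $\Hom^{\mathrm{cts}}_\Gamma(\BB_x,W)$. By Lemma~\ref{lem:family}, $\BB_x$ is non-zero and has a finite filtration with all graded pieces isomorphic to $\hot\,\Pi(V_{v,x})$. So this dual contains $\HH(x)$, and has a finite filtration whose graded pieces embed in $\HH(x)$.
\end{proof}

Let $A\subset\End(\mathcal M)$ be the finite $\Lambda_S$-algebra generated by the $h_\lambda$. The dihedral condition defines a closed subset of $\Spec A$. Since $\mathcal M$ is a faithful finite $A$-module, $\EE(x)$ is the set of $\Qbar_p$-points of $A$ above $x$ which lie outside this closed subset.

\subsection{Classical points}
We first show that $\HH(x)$ can be computed before completion.

\begin{lemma}\label{lem:extend}
For each $v\in S$, suppose that $\Pi_v=\Pi(V_{v,x})$ is the universal completion of a locally analytic representation $\Pi'_v$ of compact type. Then every continuous $\Gamma$-equivariant multilinear map $f:\prod\Pi'_v\to W$ extends uniquely to an element of $\HH(x)$.
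\end{lemma}

\begin{proof}
Any continuous $\SL_2(\Q_p)$-invariant seminorm on $\Pi'_v$ is bounded by a multiple of the norm of $\Pi_v$. Indeed, the centre acts by a unitary character, so the maximum of finitely many translates of the seminorm is $\GL_2(\Q_p)$-invariant.

For $y=(y_v)$, put $N(y)=\sup_{g\in G}\|f(gy)\|$. This is finite, because $\Gamma$ is cocompact and preserves the norm on $W$. In each variable, $N$ is an $\SL_2(\Q_p)$-invariant seminorm. It is a supremum of continuous seminorms, so it is continuous by the Banach--Steinhaus theorem. Hence the supremum of $N(y)$, as one variable ranges over the vectors of norm at most $1$ in $\Pi_v$, is finite. This supremum has the same properties in the remaining variables. By induction, $f$ is bounded for the norms of the $\Pi_v$.
\end{proof}

\begin{prop}\label{prop:regular}
Let $i\in\Z^S$ and $w=w^0+mi$, and assume that $|w_v|\ge2$ for all $v$.
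\begin{enumerate}
\item If $x=(u^{i_v}\zeta_v)$ with $\zeta_v\in\mu_{p^\infty}$, then every element of $\EE(x)$ is $\theta_\pi$ for some cuspidal $\pi$ of the cohomological weight $k(w)$.
\item If $x=(u^{i_v})$, then $\EE(x)=\Theta(w)$.
\end{enumerate}
\end{prop}

\begin{proof}
The weight $k(w)$ is cohomological since $m$ is even. By~\eqref{eq:special}, each $V_{v,x}$ is irreducible and is a twist of a de Rham representation. By Theorem~\ref{thm:local}(2), $\Pi(V_{v,x})$ has a dense subrepresentation which is a twist of $\Sym^{|w_v|-1}\otimes\kappa_v$, with $\kappa_v$ smooth. Put $W'=W\otimes\bigotimes_v\Sym^{|w_v|-1}$. Restriction and Frobenius reciprocity give an injection
$$\HH(x)\hookrightarrow\Hom_\Gamma\Bigl(\bigotimes\kappa_v,W'\Bigr)=\Hom_G\Bigl(\bigotimes\kappa_v,\mathcal A\Bigr),$$
where $\mathcal A$ is the space of smooth $\Gamma$-equivariant maps $G\to W'$. By strong approximation, $\mathcal A$ is the space of $U$-invariant automorphic forms on $H$ of weight $k(w)$. The trivial representation does not occur, as $|w_v|\ge2$. Theorem~\ref{thm:LL} and the Jacquet--Langlands correspondence give~(1).

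In case~(2), we may take $\kappa_v=\pi^0$, and the injection is bijective by Theorem~\ref{thm:local}(1) and Lemma~\ref{lem:extend}. By Theorem~\ref{thm:LL}, the non-dihedral systems on the right are exactly those of $\Theta(w)$.
\end{proof}

\subsection{Points of partial weight one}
Let $B'/F$ be the quaternion algebra ramified exactly at $S$ and at the real places other than the $\tau_v$. Let $\mathcal A'$ be the space of automorphic forms on $\SL_1(B')$ which are holomorphic of weight one at the $\tau_v$, and of type $\Sym^{k_\tau-2}$ at the other real places. We need the following form of $p$-adic uniformization.

\begin{theorem}[\v{C}erednik, Drinfeld, Rapoport--Zink]\label{thm:unif}
For a suitable isomorphism $B'\otimes_F\A_F^\infty\simeq D^S\times M_2(\A_F^{\infty,S})$, there is an isomorphism of $(D^1)^S\times\SL_2(\A_F^{\infty,S})$-modules
$$\varinjlim_{U',\,n}\bigl(H^0(\Omega_n^S,\omega^{\boxtimes S})\otimes_L W\bigr)^{H(F)\cap U'}\simeq\mathcal A'\otimes_{\Qbar_p}\C_p,$$
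where $U'$ runs over the open subgroups of $U$.
\end{theorem}

To extract this from the literature, choose a CM quadratic extension of $F$ in which all primes above $p$ split, and form the associated unitary similitude group with derived group $\SL_1(B')$. Its Shimura variety is uniformized by a product of Drinfeld towers~\cite[Thm.~6.50, Cor.~6.51]{RZ}; see also~\cite{Var}. A geometrically connected component of this tower of varieties is the tower of quotients $(H(F)\cap U')\backslash\Omega_n^S$. On that component, the automorphic bundle defining $\mathcal A'$ is built from the rank two summands of the de Rham cohomology of the universal abelian scheme: one takes the Hodge line at each $\tau_v$, and $\Sym^{k_\tau-2}$ at the other $\tau$. On $\Omega_n^S$, these summands are constant, with $H(F)$ acting by its standard representations~\cite[Prop.~5.15]{RZ}, and the Hodge lines are the tautological bundles $\omega$. Taking sections and applying GAGA gives the statement above.

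\begin{prop}\label{prop:one}
Suppose that each $V_{v,x}$ is a twist of an irreducible representation with finite image. Let $\kappa_v$ be the supercuspidal representation attached to the latter by the classical Langlands correspondence. Then $\EE(x)=\Theta(0;(\kappa_v))$.
\end{prop}

\begin{proof}
Theorem~\ref{thm:local}(3) and Lemma~\ref{lem:extend} give
$$\HH(x)=\Bigl(\hot_v\,(\Pi(V_{v,x})^{\an})^*\otimes W\Bigr)^\Gamma .$$
Completed extension of scalars to $\C_p$ commutes with invariants, since $\C_p$ has a Banach basis over $L$. Let $\rho_v$ be the transfer of $\kappa_v$ to $D^\times$. By Theorem~\ref{thm:local}(4), the K\"unneth formula for Stein spaces, and Theorem~\ref{thm:unif}, there is a Hecke equivariant isomorphism
$$\HH(x)\otimes\C_p\simeq\Hom_{(D^1)^S}\Bigl(\bigotimes\rho_v,\ \mathcal A'^{\,U}\Bigr)\otimes\C_p .$$
By Theorem~\ref{thm:LL}, the non-dihedral systems on the right are exactly those of the non-dihedral automorphic representations of $B'^\times$ which have weight $k(0)$, a $U$-fixed vector, and a twist of $\rho_v$ at each $v\in S$. These are not characters, because $\dim\rho_v>1$. The Jacquet--Langlands correspondence now gives the result.
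\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}(1)}
It suffices to prove the following.

\begin{prop}\label{prop:ray}
Let $b\in\Z_{>0}^S$. There are only finitely many integers $s>0$ such that $k(sb)$ is cohomological and $\Theta(sb)$ is non-empty.
\end{prop}

\begin{proof}
Otherwise there are infinitely many such $s$ of the form $s_0+mj$, where $s_0$ is one of them. Take $w^0=s_0b$. Let $\Lambda=\OL\llbracket Y-1\rrbracket$, with fraction field $\KK$, and specialize by $Y_v\mapsto Y^{b_v}$. Write $\EE(y)$ for the set of systems at $Y=y$. By Proposition~\ref{prop:regular},
\begin{equation}\label{eq:ray}
\EE(u^j)=\Theta((s_0+mj)b)\qquad\text{for }|j|\text{ large}.
\end{equation}

Let $A'$ be the reduced quotient of $A\otimes_{\Lambda_S}\Lambda$ given by those irreducible components which dominate $\Spec\Lambda$ and are not contained in the dihedral locus. A proper closed subset of $\Spec\Lambda$ contains only finitely many points $y$. So for all but finitely many $y$, the algebra $A'$ is \'etale above $y$, and its points there are exactly $\EE(y)$. In particular, $A'\ne0$. Let $P_\lambda$ be the norm from $A'\otimes\KK$ to $\KK$ of $t^3-h_\lambda t^2+h_\lambda t-1$. Since $\Lambda$ is normal, $P_\lambda\in\Lambda[t]$. Outside a finite set of points independent of $\lambda$, we have
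$$P_\lambda|_{Y=y}=\prod_{\theta\in\EE(y)}\bigl(t^3-\theta(\lambda)t^2+\theta(\lambda)t-1\bigr).$$

Let $E=F^{\gal}(\mu)$, and choose a principal unit $y_0$ with $y_0^2=\gamma^{-s_0}$. We check the three hypotheses of Theorem~\ref{thm:rigid}.

(A) At $Y=y_0\zeta$, the ratio~\eqref{eq:ratio} is $\nu^{w_v^0}\zeta^{2b_va}$. It has finite order, takes values in $E(\zeta)$, and is non-trivial for almost all $\zeta$. Then $V_v$ is irreducible with finite projective image, so it is a twist of a representation with finite image, and Proposition~\ref{prop:one} applies. Any $\sigma\in\Aut(\C/E(\zeta))$ fixes the ratio. The classical Langlands correspondence commutes with $\Aut(\C)$ up to twist, so ${}^\sigma\kappa_v$ is a twist of $\kappa_v$. By~\eqref{eq:conj}, $\sigma$ preserves $\EE(y_0\zeta)$. Thus $P_\lambda$ specializes into $E(\zeta)[t]$. The required bounds follow from Lemma~\ref{lem:rational}(2) in the fixed weight $k(0)$.

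(B) Every conjugate of $\pi^0$ is a twist of $\pi^0$. By~\eqref{eq:conj} and~\eqref{eq:ray}, $P_\lambda$ specializes into $E[t]$ at $u^j$. The bounds follow from Lemma~\ref{lem:rational}(2), as the weight is $O(|j|+1)$.

(C) This follows from Proposition~\ref{prop:regular}(1) and Lemma~\ref{lem:rational}, on taking direct sums of the representations $r_{\pi'}$.

By Theorem~\ref{thm:rigid}, the representations $r_\pi$ with $\theta_\pi\in\EE(u^j)$ and $|j|$ large all factor through a single compact $p$-adic Lie group. Let $\mathfrak g$ be its Lie algebra over $\Qbar_p$. Each $r_\pi$ has Zariski dense image, and so induces a surjection $\mathfrak g\to\mathfrak{so}_3$. A finite-dimensional Lie algebra has finitely many simple quotients. Hence these representations of $\mathfrak g$ fall into finitely many isomorphism classes. Two of the $r_\pi$ in the same class are isomorphic on an open subgroup of $G_{F,\Sigma}$, and so have the same Hodge--Tate weights. But these weights include $(s_0+mj)b_v$, which is unbounded. This is a contradiction.
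\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}(2)}\label{sec:count}
In this subsection, $S$ denotes the original set of primes. If a base change was made in~\S\ref{sec:reductions}, we specialize $\mathcal M$ by identifying the two variables above each $v\in S$, and we identify the corresponding weights.

The size of $\EE(x)$ is at most the number of generators of $\mathcal M$. A representation $r_\pi$ with dense image is determined by its restriction to $G_{F'}$, and determines $\pi$ up to twist. Only a bounded number of twists of $\pi$ are newforms of level dividing $\n$. So, by Proposition~\ref{prop:regular}(2), there are $O(1)$ of our forms in each weight with all $w_v=k_v-1\ge2$. The proof of the inclusion $\Theta(w)\subset\EE(x)$ applies equally if some $w_v=1$, so the same bound holds in those weights, of which there are $O(X^{|S|-1})$. It remains to count the weights with all $w_v\ge2$, and we may restrict to one class $w=w^0+mi$.

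The image in $\Spec\Lambda_S$ of the non-dihedral locus of $\Spec A$ is constructible. So there is a non-zero $f\in\Lambda_S$ such that, on the points where $f\ne0$, the set $\EE(x)$ is either always empty or never empty. Suppose that it is never empty. Choose $i\in\Z^S_{>0}$ with $f((u^{i_v}))\ne0$, and put $w=w^0+mi$. The series $f((u^{i_v}Y^{w_v}))$ is non-zero, and so has finitely many zeros. Taking $Y=u^j$ shows that $\Theta((1+mj)w)$ is non-empty for all large $j$. This contradicts Proposition~\ref{prop:ray}.

Thus all the weights to be counted satisfy $f((u^{i_v}))=0$. Scale $f$ so that its reduction $\bar f$ modulo the maximal ideal of $\OL$ is non-zero. If the $q_v$ are sufficiently rapidly increasing powers of $p$, then $\bar f((Y^{q_v}))\ne0$. Indeed, $Y^{q_v}-1=(Y-1)^{q_v}$ in characteristic $p$, and the lexicographically least monomial of $\bar f$ gives the unique term of least degree. For every $i$, the series $f((u^{i_v}Y^{q_v}))$ has this same reduction. By Weierstrass preparation, it has $O(1)$ zeros, uniformly in $i$. So each coset of $\Z\cdot(q_v)$ in $\Z^S$ contains $O(1)$ solutions. Only $O(X^{|S|-1})$ cosets meet a box of side $X$, and the theorem follows. \qed

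\appendix

\section{Rigidity of families with small fields of coefficients}
\setcounter{subsubsection}{0}

Let $\Lambda=\OL\llbracket Y-1\rrbracket$, with fraction field $\KK$. Let $u,y_0\in\OL$ be principal units, with $u$ not a root of unity, and let $E\subset L$ be a number field.

\begin{theorem}\label{thm:rigid}
For each $\lambda\notin\Sigma$, let $P_\lambda\in\Lambda[t]$ be monic of degree $n$. Assume that the following hold for $\zeta\in\mu_{p^\infty}$ and $|j|\ge j_0$, outside a finite set of values of $Y$ independent of $\lambda$.
\begin{enumerate}
\item[(A)] At $Y=y_0\zeta$, the coefficients of $P_\lambda$ lie in $E(\zeta)$. For each $\lambda$, their denominators and the absolute values of their conjugates are bounded independently of $\zeta$.
\item[(B)] At $Y=u^j$, the coefficients of $P_\lambda$ lie in $E$. For each $\lambda$, their conjugates are bounded independently of $j$. They become integral on multiplication by $\ell^{C(|j|+1)}$, for an integer $C$ independent of $j$ and $\lambda$.
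\item[(C)] At $Y=u^j\zeta$, the coefficients of the $P_\lambda$ are algebraic. For each $\sigma\in G_E$, the $\sigma$-conjugates of these polynomials are the characteristic polynomials of Frobenius of a continuous semisimple representation $G_{F,\Sigma}\to\GL_n(\Qbar_p)$.
\end{enumerate}
Let $r_j$ be the representation in \textup{(C)} for $\zeta=1$ and $\sigma=1$. Then all the $r_j$ factor through a single quotient of $G_{F,\Sigma}$ which is a $p$-adic Lie group.
\end{theorem}

We view $\Lambda$ as the ring of measures on $\Z_p$, so that $Y^e$ is the Dirac measure at $e$. The first two lemmas are close to arguments of Stubley~\cite{Stu}.

\begin{lemma}\label{lem:support}
Every coefficient $f$ of $P_\lambda$ has finite support.
\end{lemma}

\begin{proof}
For this proof we may enlarge $E$ to contain $\mu_{2p}$. Let $\zeta$ have large order, and put $q=[E(\zeta):E]$. The conjugates of $\zeta$ over $E$ are the $\zeta\xi$ with $\xi^q=1$. Write
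$$f(y_0\zeta)=\sum_{a=0}^{q-1}c_a\zeta^a,\qquad c_a\in E .$$
Let $\vartheta$ be an integral generator of $E$, with minimal polynomial $g$ over $\Q$. Then $g'(\vartheta)\OL_{E(\zeta)}\subset\Z[\zeta][\vartheta]$. So by~(A) there is an integer $\delta>0$, independent of $\zeta$, with $\delta c_a\in\OL_E$. For each $\iota:E\to\C$, orthogonality of characters shows that $\sum_a|\iota c_a|^2$ is the mean of $|\iota'f(y_0\zeta)|^2$ over the extensions $\iota'$ of $\iota$ to $E(\zeta)$. This is bounded by~(A). Hence the $c_a$ lie in a fixed finite set, and boundedly many of them are non-zero.

It follows that there are $c_1,\dots,c_r\in E$ such that
$$f(y_0Y)-c_1Z_1-\dots-c_rZ_r$$
vanishes at points of $\mu_{p^\infty}^{r+1}$ with infinitely many different first coordinates. By a theorem of Monsky~\cite[Thm.~2.6]{Mon}, the zeros in $\mu_{p^\infty}^{r+1}$ of an element of $\OL\llbracket\Z_p^{r+1}\rrbracket$ form a finite union of cosets of subgroups. One of these cosets has infinite first projection. It therefore contains all the points $(\xi_0\xi^{e_0},\dots,\xi_r\xi^{e_r})$ with $\xi\in\mu_{p^\infty}$, for certain $\xi_i\in\mu_{p^\infty}$ and $e_i\in\Z_p$ with $e_0\ne0$. By Weierstrass preparation,
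$$f(y_0\xi_0Y^{e_0})=\sum_{i=1}^rc_i\xi_iY^{e_i}.$$
The measure on the left is obtained from $f$ by multiplying by the nowhere vanishing function $e\mapsto(y_0\xi_0)^e$, and then pushing forward along the injection $e\mapsto e_0e$. So $f$ has finite support.
\end{proof}

Let $\Xi_\ell\subset\Z_p$ be the abstract subgroup generated by the supports of the coefficients of the $P_\lambda$ with $\lambda\mid\ell$. It is finitely generated. Put $\Xi=\sum_\ell\Xi_\ell$, and $\Xi_Q=\sum_{\ell\in Q}\Xi_\ell$ for a set $Q$ of rational primes. The map $e\mapsto u^e$ is injective on $\Z_p$, and its image contains no root of unity other than $1$.

\begin{lemma}\label{lem:algebraic}
The numbers $u^e$ with $e\in\Xi$ are algebraic, and the rule $\sigma(u^e)=u^{\sigma e}$ defines an action of $G_E$ on the group $\Xi$. Moreover, $\Xi=\bigoplus_\ell\Xi_\ell$. If $f=\sum c_eY^e$ is a coefficient of $P_\lambda$ and $c_e\ne0$, then:
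\begin{enumerate}
\item $c_e$ is algebraic, and $\sigma c_e=c_{\sigma e}$;
\item $u^e$ has absolute value $1$ at all places of $\Qbar$ not above $\ell$, including the infinite ones;
\item $|\mathrm{ord}(u^e)|\le C\,\mathrm{ord}(\ell)$ at the places above $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
For large $j$, the linear recurrence sequence $f(u^j)=\sum c_e(u^e)^j$ takes values in $E$. Its minimal recurrence is therefore defined over $E$. So the $u^e$ are algebraic, and hence so are the $c_e$. As the expression is unique, $G_E$ permutes the pairs $(c_e,u^e)$. This gives~(1), and the action on $\Xi$.

By Vandermonde's determinant, $c_eu^{ej}$ is a fixed $\Qbar$-linear combination of finitely many consecutive terms $f(u^j),f(u^{j+1}),\dots$. Letting $j\to+\infty$ and $j\to-\infty$ in~(B) gives~(2) and~(3).

Finally, suppose that $\sum e_\ell=0$ with $e_\ell\in\Xi_\ell$. By~(2), each $u^{e_\ell}$ then has absolute value $1$ at every place. By Kronecker's theorem it is a root of unity, so $e_\ell=0$.
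\end{proof}

So far, the degree of $u^e$ could grow with $\lambda$. The main step is to rule this out.

\begin{lemma}\label{lem:field}
There is a number field $E'$ which contains $u^e$ for every $e\in\Xi$.
\end{lemma}

\begin{proof}
Let $\Lambda_2=\OL\llbracket Y-1,Z-1\rrbracket$. For $\sigma\in G_E$, define $P^\sigma_\lambda\in\Lambda_2[t]$ by replacing each coefficient $f=\sum c_eY^e$ of $P_\lambda$ by
$$f^\sigma(Y,Z)=\sum c_eY^eZ^{\sigma e}.$$
By Lemma~\ref{lem:algebraic}(1),
$$f^\sigma(u^j,\sigma^{-1}\zeta)=\sigma^{-1}\bigl(f(u^j\zeta)\bigr).$$
So by~(C), the $P_\lambda^\sigma$ specialize to the Frobenius polynomials of a representation of $G_{F,\Sigma}$ at a Zariski dense set of points of $\Lambda_2$. Evaluation at these points embeds the compact ring $\Lambda_2$ as a closed subring of a product of copies of $\Qbar_p$. By the Chebotarev density theorem, the representations glue to a continuous $n$-dimensional determinant $\mathcal D^\sigma$ of $G_{F,\Sigma}$ over $\Lambda_2$, in the sense of~\cite{Che}, with Frobenius polynomials $P_\lambda^\sigma$. At $Z=1$ we obtain a determinant $\mathcal D$ over $\Lambda$ with Frobenius polynomials $P_\lambda$. It does not depend on $\sigma$.

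Let $\mathcal R$ be the universal deformation ring over $\OL$ of the reduction of $\mathcal D$. It is Noetherian~\cite[\S3]{Che}. It is topologically generated by the coefficients of the Frobenius polynomials, even if finitely many primes are omitted. Regard $\Lambda$ as an $\mathcal R$-algebra through $\mathcal D$. The continuous $\OL$-derivations $\mathcal R\to\Lambda$ form a $\Lambda$-module of finite rank, say $r_0$. Differentiating $\mathcal D^\sigma$ in $Z$ at $Z=1$ gives such a derivation $\partial_\sigma$. On the Frobenius coefficient corresponding to $f$, it takes the value $\sum_e c_e\,(\sigma e)\,Y^e$.

Take $\sigma_1,\dots,\sigma_s\in G_E$ with $s>r_0$. The space $\mathcal V\subset\KK^s$ of relations $\sum\beta_i\partial_{\sigma_i}=0$ is non-zero. It is cut out by the linear equations
\begin{equation}\label{eq:relations}
\sum_{i=1}^s\beta_i\sum_ec_e\,(\sigma_ie)\,Y^e=0,
\end{equation}
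one for each coefficient of each $P_\lambda$. The equations for $\lambda$ above some finite set $Q_1$ of rational primes already cut out $\mathcal V$. Since finitely many primes may be omitted, so do the equations for $\lambda$ above a finite set $Q_2$ disjoint from $Q_1$.

Hence the reduced echelon basis of $\mathcal V$ has entries in both of the fields $L(Y^e:e\in\Xi_{Q_1})$ and $L(Y^e:e\in\Xi_{Q_2})$. The $Y^e$ are linearly independent over $L$, and $\Xi_{Q_1}\cap\Xi_{Q_2}=0$. So these are fields of rational functions in disjoint sets of independent variables, and their intersection is $L$. Thus $\mathcal V$ contains a non-zero vector $(\beta_i)\in L^s$. For this vector, \eqref{eq:relations} says that $\sum_i\beta_i\,(\sigma_ie)=0$ for every $e$ in the support of a coefficient, and so for every $e\in\Xi$.

We have shown that the homomorphisms $e\mapsto\sigma e$, for $\sigma\in G_E$, span a finite-dimensional subspace of $\Hom(\Xi,L)$. For some finite $Q$, restriction to $\Xi_Q$ is injective on this subspace. So any $\sigma$ which fixes $\Xi_Q$ pointwise fixes $\Xi$ pointwise. We may take $E'=E(u^e:e\in\Xi_Q)$.
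\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Let $d'=[E':\Q]$, and let $e$ lie in the support of a coefficient of $P_\lambda$. By Lemma~\ref{lem:algebraic}(2) and Kronecker's theorem, $e$ is determined by the valuations of $u^e$ at the primes of $E'$ above $\ell$. There are at most $d'$ such primes. By Lemma~\ref{lem:algebraic}(3), each valuation is an integer of absolute value at most $Cd'$. So the support has at most
$$r=(2Cd'+1)^{d'}$$
elements, \emph{independently of $\lambda$}.

The measures supported on at most $r$ points form a closed subset of $\Lambda$, since they are the image of the compact space $(\OL\times\Z_p)^r$. By the Chebotarev density theorem, this subset contains $\operatorname{tr}\mathcal D(g)$ for every $g\in G_{F,\Sigma}$.

Let $N$ be the intersection of the kernels of $r_j$ for $r+1$ consecutive large values of $j$. The quotient $G_{F,\Sigma}/N$ is a compact linear group over a finite extension of $\Q_p$, and so it is a $p$-adic Lie group. For $g\in N$, the measure $\operatorname{tr}\mathcal D(g)-n$ is supported on at most $r+1$ points, and it vanishes at $r+1$ consecutive powers of $u$. By Vandermonde's determinant, it is zero. Therefore every $r_j$ has constant trace $n$ on $N$. As $N$ is normal, $r_j|_N$ is semisimple, and so it is trivial.
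\end{proof}

\begin{thebibliography}{CDN20}

\bibitem[BGV13]{BGV} B.~Balasubramanyam, E.~Ghate, and V.~Vatsal, \emph{On local Galois representations associated to ordinary Hilbert modular forms}, Manuscripta Math. 142 (2013).

\bibitem[BB10]{BB} L.~Berger and C.~Breuil, \emph{Sur quelques repr\'esentations potentiellement cristallines de $\GL_2(\Q_p)$}, Ast\'erisque 330 (2010).

\bibitem[BR93]{BR} D.~Blasius and J.~Rogawski, \emph{Motives for Hilbert modular forms}, Invent. Math. 114 (1993).

\bibitem[Bre03]{Bre} C.~Breuil, \emph{Sur quelques repr\'esentations modulaires et $p$-adiques de $\GL_2(\Q_p)$. II}, J. Inst. Math. Jussieu 2 (2003).

\bibitem[CTS21]{CS} F.~Calegari and N.~Talebizadeh Sardari, \emph{Vanishing Fourier coefficients of Hecke eigenforms}, Math. Ann. 381 (2021).

\bibitem[Che14]{Che} G.~Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, in Automorphic Forms and Galois Representations, Vol.~1, Cambridge Univ. Press, 2014.

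\bibitem[Col10]{Col10} P.~Colmez, \emph{Repr\'esentations de $\GL_2(\Q_p)$ et $(\varphi,\Gamma)$-modules}, Ast\'erisque 330 (2010).

\bibitem[Col19]{Col19} P.~Colmez, \emph{Correspondance de Langlands locale $p$-adique et changement de poids}, J. Eur. Math. Soc. 21 (2019).

\bibitem[CD14]{CD} P.~Colmez and G.~Dospinescu, \emph{Compl\'et\'es universels de repr\'esentations de $\GL_2(\Q_p)$}, Algebra Number Theory 8 (2014).

\bibitem[CDN20]{CDN} P.~Colmez, G.~Dospinescu, and W.~Nizio{\l}, \emph{Cohomologie $p$-adique de la tour de Drinfeld: le cas de la dimension 1}, J. Amer. Math. Soc. 33 (2020).

\bibitem[CDP14]{CDP} P.~Colmez, G.~Dospinescu, and V.~Pa\v{s}k\={u}nas, \emph{The $p$-adic local Langlands correspondence for $\GL_2(\Q_p)$}, Camb. J. Math. 2 (2014).

\bibitem[DLB17]{DLB} G.~Dospinescu and A.-C.~Le Bras, \emph{Rev\^etements du demi-plan de Drinfeld et correspondance de Langlands $p$-adique}, Ann. of Math. 186 (2017).

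\bibitem[GV04]{GV} E.~Ghate and V.~Vatsal, \emph{On the local behaviour of ordinary $\Lambda$-adic representations}, Ann. Inst. Fourier 54 (2004).

\bibitem[Hid11]{Hida} H.~Hida, \emph{Hecke fields of analytic families of modular forms}, J. Amer. Math. Soc. 24 (2011).

\bibitem[Kat78]{Katz} N.~Katz, \emph{$p$-adic $L$-functions for CM fields}, Invent. Math. 49 (1978).

\bibitem[LL79]{LL} J.-P.~Labesse and R.~Langlands, \emph{$L$-indistinguishability for $\SL(2)$}, Canad. J. Math. 31 (1979).

\bibitem[Leh47]{Leh} D.~H.~Lehmer, \emph{The vanishing of Ramanujan's function $\tau(n)$}, Duke Math. J. 14 (1947).

\bibitem[Mon81]{Mon} P.~Monsky, \emph{On $p$-adic power series}, Math. Ann. 255 (1981).

\bibitem[MS15]{MS} R.~Moy and J.~Specter, \emph{There exist non-CM Hilbert modular forms of partial weight 1}, Int. Math. Res. Not. (2015).

\bibitem[Pan22]{Pan} L.~Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves}, Forum Math. Pi 10 (2022).

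\bibitem[PT21]{PT} V.~Pa\v{s}k\={u}nas and S.-N.~Tung, \emph{Finiteness properties of the category of mod $p$ representations of $\GL_2(\Q_p)$}, Forum Math. Sigma 9 (2021).

\bibitem[RZ96]{RZ} M.~Rapoport and Th.~Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Studies 141, Princeton Univ. Press, 1996.

\bibitem[Ski09]{Ski} C.~Skinner, \emph{A note on the $p$-adic Galois representations attached to Hilbert modular forms}, Doc. Math. 14 (2009).

\bibitem[Stu21]{Stu} E.~Stubley, \emph{Classical forms of weight one in ordinary families}, arXiv:2111.04834.

\bibitem[TS18]{Sar} N.~Talebizadeh Sardari, \emph{Bounds on the multiplicity of the Hecke eigenvalues}, arXiv:1810.02014.

\bibitem[Tay89]{Tay} R.~Taylor, \emph{On Galois representations associated to Hilbert modular forms}, Invent. Math. 98 (1989); part II in Elliptic Curves, Modular Forms, and Fermat's Last Theorem, International Press, 1995.

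\bibitem[Van24]{Van} A.~Vanhaecke, \emph{Cohomologie de syst\`emes locaux $p$-adiques sur les rev\^etements du demi-plan de Drinfeld}, arXiv:2405.10048.

\bibitem[Var98]{Var} Y.~Varshavsky, \emph{$p$-adic uniformization of unitary Shimura varieties. II}, J. Differential Geom. 49 (1998).

\end{thebibliography}

\end{document}
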